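\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\title{\sc Large Data for the $L^2$-Critical Nonlinear Schr\"odinger Equation on Asymptotically Conic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $iu_t+\Delta_gu=\pm|u|^{4/d}u$ is globally well-posed in $L^2$ for every non-trapping asymptotically conic metric $g$ on $\R^d$, $d\ge3$. The data are arbitrary in the defocusing case, and have mass below that of the Euclidean ground state in the focusing case. Conjugate points are allowed. The proof rests on Dodson's theorems for the flat metric and on a global in time inverse Strichartz theorem for $e^{it\Delta_g}$. For asymptotically Euclidean metrics we also show that the only obstruction to scattering is a solution with relatively compact orbit. We exclude it in the defocusing case for a class of metrics that contains the small perturbations of the flat one.
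\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{intro}

Let $d\ge3$, let $\gamma\in\{-1,1\}$ and let $g$ be a smooth Riemannian metric on $\R^d$. We always assume that $g$ is \emph{non-trapping}, that is, every geodesic tends to infinity in both directions. We also assume that $g$ is \emph{asymptotically conic}: in polar coordinates $x=r\omega$, for large $r$,
\begin{equation}\label{conic}
g=dr^2+r^2\,\mathsf h(1/r),
\end{equation}
where $\mathsf h(\eps)$ is a family of metrics on $\mathbb S^{d-1}$, smooth up to $\eps=0$. If $\mathsf h(0)$ is the standard metric, we call $g$ \emph{asymptotically Euclidean}. Put $q=\frac{2(d+2)}d$. By the estimates of Hassell and Zhang~\cite{HZ} and the argument of Cazenave and Weissler~\cite{CW}, the problem
\begin{equation}\label{nls}
i\partial_tu+\Delta_gu=\gamma|u|^{\frac4d}u,\qquad u(0)=u_0\in L^2,
\end{equation}
has a unique maximal solution in $C_tL^2_x\cap L^q_{t,\loc}L^q_x$. The mass $\|u(t)\|_2^2$ is conserved. The solution can be continued as long as its $L^q_{t,x}$ norm is finite, and for small data this norm is bounded on the whole line.

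For the flat metric, large data are well understood. Bourgain~\cite{Bo1}, Merle and Vega~\cite{MV} and Keraani~\cite{Ke} used refinements of the Strichartz inequality to describe how solutions concentrate in low dimensions. B\'egout and Vargas~\cite{BV} obtained such a refinement in all dimensions, from Tao's bilinear restriction theorem~\cite{Ta} and the Whitney decomposition of~\cite{TVV}. This led to the construction of minimal blow-up solutions~\cite{TVZ}, and finally to the following theorem of Dodson~\cite{D1,D2}. Let $Q$ be the ground state of $\Delta Q-Q+Q^{1+4/d}=0$ on flat $\R^d$, and set
\[
m_*=\infty\ \text{ if }\gamma=1,\qquad m_*=\|Q\|_2^2\ \text{ if }\gamma=-1 .
\]
\emph{If $g$ is flat and $\|u_0\|_2^2<m_*$, then $u$ is global and belongs to $L^q(\R\times\R^d)$.}

It is natural to ask whether this survives when the metric is curved. For the energy-critical equation there are several results of this kind, due to Ionescu, Pausader and Staffilani~\cite{IPS}, Ionescu and Pausader~\cite{IP}, Killip, Visan and Zhang~\cite{KVZ}, and Jao~\cite{J1}. The last paper treats compactly supported perturbations of $\R^3$, with scattering for small perturbations. At the $L^2$ level there is an additional loss of compactness, since a concentrating bubble may move with any velocity. Inverse Strichartz theorems without translation invariance were proved by Jao, Killip and Visan~\cite{JKV} and by Jao~\cite{J2}, for certain potentials. Large data results were obtained on three-dimensional hyperbolic space by Wilson and Yu~\cite{WY}, and for the inverse-square potential in~\cite{IS}. We know of no such result for the metrics~\eqref{conic}. Their curvature need not disappear when one zooms out, and they may have conjugate points arbitrarily far from the origin. At such points the dispersive estimate fails.

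In this paper we settle the global existence problem for all these metrics. We do not construct a profile decomposition. Instead, we extract a single bubble from a minimal blow-up sequence and follow the weak limit of the sequence along the geodesic that carries it. If this limit has finite $L^q$ norm, it leaves behind a component which can be removed, and this contradicts minimality.

The main results are stated at the end of this section. In Section~\ref{refine} we prove the inverse Strichartz theorem. Section~\ref{preli} describes the evolution of a bubble. Global existence is proved in Section~\ref{global}, and scattering is studied in Section~\ref{further}.

We write $U(t)=e^{it\Delta_g}$, $H=\sqrt{-\Delta_g}$, $F(u)=|u|^{4/d}u$, $|g|=\det g$, $2^*=\frac{2d}{d-2}$, $\jb x=(1+|x|^2)^{1/2}$ and $B_R=\{|x|<R\}$. Lebesgue norms on $(\R^d,g)$ use the measure $|g|^{1/2}dx$, which is comparable to $dx$. For an interval $J$, $L^q(J)$ stands for $L^q(J\times\R^d)$. For $D\ge1$, $g_D$ is the metric with matrix $g(Dx)$, and $p_D(x,\eta)=g^{jk}(Dx)\eta_j\eta_k$. As $D\to\infty$, $g_D$ converges in $C^\infty_\loc(\R^d\setminus\{0\})$ to the cone $g_\infty=dr^2+r^2\mathsf h(0)$. We fix an even $\varphi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. We pass to subsequences without changing notation.

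We recall the Strichartz estimates~\cite[Theorems 1.1 and 1.2]{HZ}. If $a_j\ge2$ and $\frac2{a_j}+\frac d{b_j}=\frac d2$, then on any interval containing $t_0$,
\begin{equation}\label{str}
\|u\|_{L^{a_1}L^{b_1}}\le C\|u(t_0)\|_2+C\|(i\partial_t+\Delta_g)u\|_{L^{a_2'}L^{b_2'}} .
\end{equation}
The pairs $(q,q)$ and $(2,2^*)$ are included. Here are our main results.

\begin{thm}\label{thmglobal}
Let $m<m_*$. If $\|u_0\|_2^2\le m$, then the solution of \eqref{nls} is global and
\[
\sup_{t\in\R}\|u\|_{L^q([t,t+1])}\le C(g,m).
\]
\end{thm}

\begin{thm}\label{thmalt}
Let $g$ be asymptotically Euclidean and let $m<m_*$. Then one of the following holds.
\begin{enumerate}
\item All solutions of mass at most $m$ satisfy $\|u\|_{L^q(\R)}\le C(g,m)$. In particular they scatter: $U(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$.
\item There is a nonzero solution of mass at most $m$ such that $\{u(t);\ t\in\R\}$ is relatively compact in $L^2$.
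\end{enumerate}
\end{thm}

\begin{thm}\label{thmscat}
Let $\gamma=1$ and let $g$ be asymptotically Euclidean. Assume that there is a smooth real function $a$ with
\begin{equation}\label{mor}
|\partial^\alpha a|\le C_\alpha\jb x^{1-|\alpha|},\qquad \nabla_g^2a\ge0,\qquad\Delta_g^2a<0 .
\end{equation}
Then the first alternative of Theorem~\ref{thmalt} holds for every $m$. Such a function exists if $|\partial^\alpha(g-I)|\le\eps_0\jb x^{-1-|\alpha|}$ for $|\alpha|\le3$, where $\eps_0>0$ depends only on $d$.
\end{thm}

A \emph{frame} is a sequence $(x_n,\xi_n,\ell_n)\in\R^d\times\R^d\times(0,\infty)$ such that
\begin{equation}\label{frame}
\ell_n^2|\xi_n|\le C(\jb{x_n}+\ell_n).
\end{equation}
To it we attach the unitary maps $G_n:L^2(dx)\to L^2(|g|^{1/2}dx)$ given by
\[
G_n\phi(x)=|g(x)|^{-\frac14}\,\ell_n^{-\frac d2}\,e^{i\xi_n\cdot(x-x_n)}\phi\Big(\frac{x-x_n}{\ell_n}\Big).
\]
Condition \eqref{frame} says that during its lifetime $\ell_n^2$ the bubble does not travel much farther than the distance over which the metric varies. We call a sequence $u_n\in C(J_n;L^2)$ \emph{controlled} if
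\[
\sup_n\Big(\|u_n\|_{L^\infty(J_n;L^2)}+\|(i\partial_t+\Delta_g)u_n\|_{L^{q'}(J_n)}\Big)<\infty .
\]
Our main linear tool is the following.

\begin{thm}\label{thminv}
Let $(u_n)$ be controlled on arbitrary intervals $J_n$, with $\inf_n\|u_n\|_{L^q(J_n)}>0$. Along a subsequence, there are a frame and times $t_n$ such that $[t_n-\ell_n^2,t_n+\ell_n^2]\subset J_n$ and $G_n^{-1}u_n(t_n)\weak\phi\neq0$ weakly in $L^2$.
\end{thm}

\begin{rmk}
For $\gamma=-1$, the bound of Theorem~\ref{thmglobal} fails at $m=\|Q\|_2^2$ for every $g$ (Remark~\ref{sharp}). For $\gamma=1$ we do not know whether the second alternative of Theorem~\ref{thmalt} ever occurs.
\end{rmk}

\section{Refinement of the Strichartz inequality}\label{refine}

We use three known results. The first replaces the dispersive estimate.

\begin{thm}[{\cite[Sections 5 and 6]{HZ}}]\label{HZ}
There is a finite decomposition $U(t)=\sum_jU_j(t)$ such that $\|U_j(t)\|_{L^2\to L^2}\le C$ and $\|U_j(t)U_j(s)^*\|_{L^1\to L^\infty}\le C|t-s|^{-d/2}$ for all $t\ne s$.
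\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{BV}}, in dimension one]\label{BV}
Let $1<a<2<b$. For a dyadic interval $I$ put $[f]_I=|I|^{\frac a2-1}\int_I|f|^a$. There is $\theta>0$ such that $\sum_I[f]_I^{b/a}\le C\sup_I[f]_I^\theta$ whenever $\|f\|_{L^2(\R)}\le1$.
\end{thm}

The third is Lee's variable coefficient version~\cite{Le} of Tao's bilinear theorem, in the rescaled form given by Blair and Sogge. For $0<h\le1$ let
\begin{equation}\label{osc}
Tf(s,x)=h^{-\frac d2}\int_{\R^d}e^{iS(s,x,\eta)/h}A(s,x,\eta)f(\eta)\,d\eta .
\end{equation}
For a cube $\tau$ we write $f_\tau=1_\tau f$.

\begin{thm}[{\cite[Theorem 2.1 and Section 3]{BS}}]\label{Lee}
Let $S$ and $A$ be smooth, with $A$ of sufficiently small support. Assume that $\partial^2_{x\eta}S$ is invertible and that the hypersurfaces $\eta\mapsto\nabla_{s,x}S$ have definite second fundamental form. Let $\frac{d+3}{d+1}<b<\frac{d+2}d$ and $\kappa=\frac{d+2}{2b}-\frac d2>0$. If $\tau,\tau'$ are dyadic cubes of side $\sigma\ge Ch^{1/2}$, at distance comparable to $\sigma$, then
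\[
\|Tf_\tau\,Tf_{\tau'}\|_{L^b(\R^{1+d})}\le Ch^{\frac d{2b}-\frac d2}(\sigma^2/h)^{-\kappa}\|f_\tau\|_2\|f_{\tau'}\|_2 .
\]
\end{thm}

The constants depend only on bounds for the derivatives of $S$ and $A$ and on the two nondegeneracy conditions. We continue with two simple lemmas.

\begin{lem}\label{steps}
Let $(u_n)$ be controlled and let $K\ge1$ be an integer. One can cut $J_n$ into $K$ intervals, and find $u_n^K$ of the form $U(t)f$ on each of them, with $\|f\|_2\le C$, such that $\|u_n-u_n^K\|_{L^\infty L^2\cap L^q}\le CK^{\frac1q-\frac1{q'}}$.
\end{lem}

\begin{proof}
Choose intervals on which $(i\partial_t+\Delta_g)u_n$ has $L^{q'}$ norm at most $CK^{-1/q'}$. On each of them take the linear solution that agrees with $u_n$ at one point, and apply \eqref{str}.
\end{proof}

\begin{lem}\label{smooth}
If $f=1_{[\lambda,2\lambda)}(H)f$ and $R\ge1$, then $\|U(t)f\|^2_{L^2(\R\times B_R)}\le CR\lambda^{-1}\|f\|_2^2$.
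\end{lem}

\begin{proof}
Let $\|f\|_2=1$ and $u=U(t)f$. The $L^2L^{2^*}$ estimate bounds the left side by $CR^2$, which suffices when $R\lambda$ is bounded. For bounded $R$ and large $\lambda$ the claim is Kato's smoothing estimate. It follows from the non-trapping resolvent bound $\|1_{B_R}(H^2-\lambda^2\pm i0)^{-1}1_{B_R}\|\le C_R/\lambda$ of~\cite{VZ}.

It remains to treat dyadic annuli $r\sim R$, with $R$ large and $R\lambda\ge1$. For a real function $a$,
\begin{equation}\label{virial}
\frac d{dt}\,2\,\mathrm{Im}\int\bar u\,\nabla a\cdot\nabla u=4\int\nabla_g^2a(\nabla u,\nabla\bar u)-\int\Delta_g^2a\,|u|^2 .
\end{equation}
Take $a'(r)=\theta(r/R)$, where $\theta$ is smooth, nondecreasing, zero on $(0,\frac12]$ and constant near infinity, and $\theta'>0$ on $[1,8]$. By \eqref{conic}, $\nabla_g^2r\ge\frac r2\mathsf h$ for large $r$. So $\nabla_g^2a\ge0$, and $\nabla^2_ga\ge cR^{-1}g$ for $R\le r\le8R$. Also $\|\Delta_g^2a\|_{d/2}\le C/R$. Hence \eqref{str} and \eqref{virial} give
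\[
\iint_{R\le r\le8R}|\nabla u|^2\le CR(\lambda+R^{-1})\le CR\lambda .
\]
For $w=H^{-2}u$ the same integral is at most $CR\lambda^{-3}$. Let $\chi$ be a cutoff to this annulus, equal to $1$ for $2R\le r\le4R$. The identity $\int\chi^2|u|^2=\int\nabla w\cdot\nabla(\chi^2\bar u)$ yields $\|\chi u\|_{L^2L^2}^2\le C(R\lambda^{-1}+R^{-1}\lambda^{-3})\le CR/\lambda$. Now sum over the annuli.
\end{proof}

As in \cite{JKV,J2}, we first select a time scale and then look for a bubble at that scale. Given intervals $I_n=[a_n,a_n+\ell_n^2]$, set
\[
\tilde u_n(s,y)=\ell_n^{d/2}u_n(a_n+\ell_n^2s,\ell_ny),\qquad(s,y)\in(0,1)\times\R^d .
\]

\begin{lem}\label{scale}
Under the hypotheses of Theorem~\ref{thminv}, there are $I_n\subset\overline{J_n}$ such that $\tilde u_n$ does not tend to $0$ in measure.
\end{lem}

\begin{proof}
Let $k_n(t)=1_{J_n}(t)\|u_n(t)\|_q^{q-1}$, which is bounded in $L^{q'}(\R)$. We have $\|u_n\|_{L^q}^q=\int\langle u_n,F(u_n)\rangle dt$. By Lemma~\ref{steps} with $K$ large, there are intervals $J_n'\subset J_n$ and a bounded sequence $f_n\in L^2$ such that $|\int_{J_n'}\langle U(t)f_n,F(u_n)\rangle dt|\ge c$. Therefore $\|\int_{J_n'}U_j(t)^*F(u_n)dt\|_2\ge c$ for some $j$.

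By interpolation in Theorem~\ref{HZ}, $\|U_j(t)U_j(s)^*\|_{L^{q'}\to L^q}\le C|t-s|^{-2/q}$. We expand the square and use a Whitney decomposition of $\{t\ne s\}$:
\[
c\le\iint\frac{k_n(t)k_n(s)}{|t-s|^{2/q}}\,dt\,ds\le C\sum_{I\text{ dyadic}}\Big(|I|^{-\frac1q}\int_Ik_n\Big)^2 .
\]
Apply Theorem~\ref{BV} to $k_n^{q'/2}$, with $a=2/q'$ and $b=2a$. We obtain intervals $I_n$ with $\int_{I_n}k_n\ge c|I_n|^{1/q}$, and we may intersect them with $\overline{J_n}$. This says that $\|\tilde u_n\|_{L^{q-1}L^q}\ge c$.

Now $\tilde u_n$ is bounded in $L^\infty L^2\cap L^qL^q\cap L^2L^{2^*}$. If it tended to $0$ in measure, it would tend to $0$ in $L^pL^p$ for $2<p<q$. By interpolation it would then tend to $0$ in $L^2L^q$, and finally in $L^{q-1}L^q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thminv}]
Take $I_n$ and $\ell_n$ from Lemma~\ref{scale}. Suppose that
\begin{equation}\label{null}
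G_n^{-1}u_n(t_n)\weak0
\end{equation}
for every frame with these $\ell_n$ and all $t_n\in I_n$ with $\inf_n\mathrm{dist}(t_n,\partial I_n)/\ell_n^2>0$. We show that $\tilde u_n\to0$ in measure. Hence \eqref{null} fails for some choice, and the theorem follows after multiplying $\ell_n$ by a small constant. We often drop the index $n$.

\medskip\noindent{\bf Step 1.} We remove the fast part of the solution.

Let $D_0=\max(1,\ell)$ and let $D$ run over $2^\N D_0$. Take a smooth dyadic partition of unity $(\chi_D)$, where $\chi_{D_0}$ lives in $B_{2D_0}$ and the other $\chi_D$ live in $D/2\le|x|\le2D$. Let $\tilde\chi_D$ be slightly wider cutoffs. For $\Lambda\ge1$ set
\[
\lambda_D=\frac{\Lambda D}{\ell^2},\qquad h_D=\frac1{D\lambda_D}=\frac{\ell^2}{\Lambda D^2},\qquad\Pi=\sum_D\chi_D\,\varphi(H/\lambda_D).
\]
Note that $\sum h_D\le2/\Lambda$. Finite speed of propagation for $\cos(tH)$ gives $\|\chi_D\varphi(H/\lambda_D)(1-\tilde\chi_D)\|\le Ch_D$. Thus $\Pi$ is bounded on $L^2$, uniformly in $\ell$ and $\Lambda$. Let $f_\lambda=1_{[\lambda,2\lambda)}(H)f$ for dyadic $\lambda$. Lemma~\ref{smooth} and Schur's test give
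\[
\|(1-\Pi)U(t)f\|_{L^2L^2}^2\le C\sum_D\Big(\sum_{\lambda\ge\lambda_D/2}(D/\lambda)^{\frac12}\|f_\lambda\|_2\Big)^2\le C\frac{\ell^2}\Lambda\|f\|_2^2 .
\]
By Lemma~\ref{steps}, $\sup_n\ell_n^{-1}\|(1-\Pi)u_n\|_{L^2(I_n;L^2)}\to0$ as $\Lambda\to\infty$. This is the $L^2$ norm in the variables of $\tilde u_n$. We fix a large $\Lambda$ and study $\Pi u_n$.

\medskip\noindent{\bf Step 2.} We reduce to oscillatory integrals.

If $\ell>1$, the term $D=D_0$ of $\Pi u_n$ can be dropped. Indeed, the functions $\varphi(\ell H/\Lambda)\chi_{D_0}f$ with $\|f\|_2\le1$ have gradient $O(\Lambda/\ell)$ in $L^2$. By finite speed of propagation they are uniformly small outside $B_{R\ell}$ for large $R$. So they form a relatively compact family in the frame $(0,0,\ell)$. By duality and \eqref{null}, this term tends to $0$ in $L^2$ at each rescaled time $s\in(0,1)$.

Next cut $I_n$ into $K$ equal intervals and discard the first. On each of the others replace $u_n$ by the linear solution that agrees with it at the left endpoint. By \eqref{str}, and because $q'<2$, the total error is $O(K^{-1/2})$ in the rescaled $L^2$ norm. We are left with $\Pi U(t)f_n$ for $0\le t\le\ell^2/K$, where $f_n$ satisfies \eqref{null}.

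Fix $D$, write $h=h_D$, and use the variables $x/D$ and $s=\Lambda t/\ell^2$. Then $U(t)\varphi(H/\lambda_D)$ becomes $e^{ish\Delta_{g_D}}\varphi(h\sqrt{-\Delta_{g_D}})$. Near the rescaled support of $\tilde\chi_D$, the metrics $g_D$ that remain are bounded in $C^\infty$. For $K\gg\Lambda$ the time $s$ is small, so the WKB construction applies (see \cite[Section 2]{BGT} or \cite[Chapter 10]{Zw}):
\[
\chi_DU(t)\varphi(H/\lambda_D)f_n=Tf^D+O_{L^\infty L^2}(h_D).
\]
Here $f^D$ is the unitary $h$-Fourier transform of the $L^2$-rescaling of $\tilde\chi_D|g|^{1/4}f_n$, so that $\sum_D\|f^D\|_2^2\le C$. The operator $T$ has the form \eqref{osc}, with $A$ compactly supported and containing the factor $\chi_D$, and
\[
\partial_sS+p_D(x,\nabla_xS)=0,\qquad S|_{s=0}=x\cdot\eta .
\]
The errors add up to $O(1/\Lambda)$. The gradient $\nabla_{s,x}S$ runs over an elliptic paraboloid. After cutting $A$ into boundedly many pieces, which we treat separately, Theorem~\ref{Lee} applies uniformly in $D$.

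\medskip\noindent{\bf Step 3.} We apply the bilinear estimate.

Let $M$ be large and let $\sigma_0\sim Mh^{1/2}$ be dyadic. Let $E_\sigma^2$ be the pointwise maximum of $|Tf^D_\tau\,Tf^D_{\tau'}|$ over dyadic cubes of side $\sigma$ which do not touch, but whose parents touch. We claim that
\begin{equation}\label{point}
|Tf^D|\le2^d\max_{\tau\text{ of side }\sigma_0}|Tf_\tau^D|+4^d\sum_{\sigma\ge\sigma_0}E_\sigma .
\end{equation}
This is a simple form of the dichotomy of Bourgain and Guth~\cite{BG}. Fix a point, and cover the $\eta$-support of $A$ by $2^d$ large dyadic cubes that touch pairwise. Among their at most $4^d$ children, of side $\sigma$, those with $|Tf^D_\tau|>E_\sigma$ again touch pairwise, so there are at most $2^d$ of them. The other children contribute at most $4^dE_\sigma$. Iteration gives \eqref{point}.

Since $\ell/D=(\Lambda h)^{1/2}$, the power of $h$ in Theorem~\ref{Lee} disappears in the variables of $\tilde u_n$. In these variables the last sum in \eqref{point} has $L^{2b}$ norm at most $C_\Lambda M^{-\kappa}\|f^D\|_2$. The supports for different $D$ have bounded overlap and $2b>2$. So the sum over $D$ has $L^{2b}$ norm at most $C_\Lambda M^{-\kappa}$.

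Now fix $M$ and consider the first term of \eqref{point}, multiplied by the normalizing factor $(\ell/D)^{d/2}$. Fix $(s,x)$, a point $\eta_0\in\tau$ in the support of $A$, and $z=\nabla_\eta S(s,x,\eta_0)$. On $\tau$, the function $S/h$ is affine in $\eta$, up to a remainder that is bounded in $C^1$ at the scale $\sigma_0$. Hence
\[
(\ell/D)^{d/2}|Tf^D_\tau(s,x)|=|\langle f_n,G\psi\rangle|,
\]
where $G$ has parameters $(Dz,\lambda_D\eta_0,\ell)$ and $\psi$ lies in a compact subset of $L^2$ that depends only on $\Lambda$ and $M$. These parameters satisfy \eqref{frame}, because $z$ is close to $x$. By \eqref{null}, this quantity tends to $0$ uniformly in $D,\tau,s$ and $x$.

We let $n$, $M$, $K$ and $\Lambda$ tend to infinity, in this order, and conclude that $\tilde u_n\to0$ in measure.
\end{proof}

\section{Preliminary results}\label{preli}

\subsection*{Propagation for long times}

Let $(X_\sigma,\Xi_\sigma)$ be the Hamiltonian flow of $p_D$. In canonical polar coordinates $(r,\omega,\rho,\mu)$ we have $r\rho=x\cdot\eta$, and $p_D=\rho^2+r^{-2}|\mu|^2_{\mathsf h(1/Dr)}$ when $Dr$ is large. On the cone $D=\infty$,
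\begin{equation}\label{cone}
|X_\sigma|^2=|x|^2+4\sigma\,x\cdot\eta+4\sigma^2p_\infty(x,\eta).
\end{equation}
So a forward trajectory of the cone reaches the origin only if $\eta$ is a negative multiple of $x$.

In the next two lemmas $\Omega$ is a compact subset of $\{\eta\ne0\}$, and we are in one of two situations. Either $D=1$, or $D$ is large and the forward trajectories of $p_\infty$ that start in $\Omega$ stay in $\{x\neq0\}$. The estimates are uniform in $D$.

\begin{lem}\label{flow}
The functions $(X_\sigma-x)/\sigma$, $\sigma>0$, are bounded in $C^\infty$ near $\Omega$, and $|\eta\cdot\partial_\eta X_\sigma|\ge c\sigma$. As $\sigma\to\infty$, $|X_\sigma|/\sigma\to2\sqrt{p_D}$ and the angle between $X_\sigma$ and $\Xi_\sigma$ tends to $0$, uniformly on $\Omega$.
\end{lem}

\begin{proof}
The lower bound follows from $X_\sigma(x,t\eta)=X_{t\sigma}(x,\eta)$ and the conservation of $p_D$. The upper bounds are clear for bounded $\sigma$. By non-trapping, or by \eqref{cone}, there is a time at which $\rho\ge c$ and $Dr$ is large on all the trajectories. From then on $\dot\rho\ge0$, so $r\sim\sigma$. Moreover $\frac d{d\sigma}|\mu|^2=O(r^{-2})|\mu|^2$, so $\mu$ is bounded. The variables $(r-2\sigma\rho,\omega,\rho,\mu)$ therefore solve an ODE whose right side is $O(\sigma^{-2})$, together with all its derivatives in these variables. By Gronwall's lemma they are bounded, together with all their derivatives in the initial point. The claims follow.
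\end{proof}

Let $\cU(\sigma)=|g_D|^{1/4}e^{ik\sigma\Delta_{g_D}}|g_D|^{-1/4}$, acting on $L^2(dx)$, and let $\Op_k$ be the semiclassical Weyl quantization. We use Egorov's theorem for bounded times and compactly supported symbols, with an $O(k)$ error in operator norm~\cite[Chapter 11]{Zw}. It needs only unitarity and bounds on the metric near the trajectories. Applying it on each dyadic time interval gives a statement for all times.

\begin{lem}\label{egorov}
Let $a\in C_c^\infty(\R^d)$, and let $\beta$ be smooth and supported in $\Omega$. Then, for $0<k\le1$,
\[
\sup_{\sigma\ge0}\big\|a(x/\jb\sigma)\,\cU(\sigma)\Op_k(\beta)-\cU(\sigma)\Op_k\big(\beta\,a(X_\sigma/\jb\sigma)\big)\big\|_{L^2\to L^2}\le Ck .
\]
\end{lem}

\begin{proof}
Let $\sigma_j=2^j\sigma_0$, with $\sigma_0$ large. We may assume $\sigma>\sigma_0$. At stage $j$ we divide $x$ and time by $\sigma_j$. The metric becomes $g_{D\sigma_j}$, the semiclassical parameter becomes $k_j=k/\sigma_j$, and $[\sigma_j,\sigma_{j+1}]$ becomes $[1,2]$. In these variables let $p$ be the Hamiltonian and
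\[
Z_j=r^2-4r\rho+4p=(r-2\sqrt p)^2+4r(\sqrt p-\rho).
\]
Choose increasing compact intervals $L_j\supset p_D(\Omega)$ inside a fixed compact subset of $(0,\infty)$, with gaps at least $c\jb j^{-2}$ between consecutive ones. For small $\delta$, the sets $\{Z_j\le\delta,\ p\in L_{j+1}\}$ lie in a fixed compact subset $\Omega'$ of $\{r>0,\rho>0\}$.

By Lemma~\ref{flow}, the flow up to time $\sigma_0$ maps $\Omega$ into $\{Z_0\le\delta/2\}$. On the cone, \eqref{cone} shows that one stage of the flow gives $Z_{j+1}=Z_j/4$. So, for $\sigma_0$ large, stage $j$ maps $\{Z_j\le\delta,\ p\in L_{j+1}\}$ into $\{Z_{j+1}\le\delta/2,\ p\in L_{j+1}\}$.

Take $0\le\beta_j\le1$ supported in $\{Z_j\le\delta,\ p\in L_{j+1}\}$ and equal to $1$ near $\{Z_j\le\delta/2,\ p\in L_j\}$, with derivatives of polynomial growth in $j$. Let $a_j$ be the symbol $a(X_{\sigma-\sigma_j}/\jb\sigma)$, written in the variables of stage $j$ and cut off to a fixed neighbourhood of $\Omega'$. By Lemma~\ref{flow}, applied to this neighbourhood, the $a_j$ are bounded in $C^\infty$, uniformly in $j$ and $\sigma$. Let $B_j$ and $A_j$ be the operators given at stage $j$ by $\Op_{k_j}(\beta_j)$ and $\Op_{k_j}(a_j)$, and let $\cU_j=\cU(\sigma_{j+1}-\sigma_j)$. With $e_j=C\jb j^Ck_j$, the symbolic calculus and Egorov's theorem give
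\[
\|B_j\|\le1+e_j,\qquad\|(1-B_{j+1})\cU_jB_j\|\le e_j,\qquad\|A_{j+1}\cU_jB_j-\cU_jB_jA_j\|\le e_j .
\]
The same bounds hold for $[0,\sigma_0]$, and for the last, incomplete, stage, which ends with the multiplication by $a(x/\jb\sigma)$. Now $\sum e_j\le Ck$. So, at a total cost $O(k)$, we can insert the $B_j$ into $\cU(\sigma)\Op_k(\beta)$, move the observable from left to right, and remove the $B_j$ again.
\end{proof}

\subsection*{The evolution in a frame}

If we change $x_n$ by $O(\ell_n)$, $\xi_n$ by $O(\ell_n^{-1})$, or $\ell_n$ by a bounded factor, then along a subsequence weak limits change only by a unitary map. By \eqref{frame}, it is therefore enough to consider frames of three kinds.
\begin{itemize}
\item The \emph{fixed} frame $(0,0,1)$.
\item \emph{Large} frames $(0,0,\ell_n)$, with $\ell_n\to\infty$.
\item \emph{Small} frames, for which $\ell_n/\jb{x_n}\to0$, and either $\xi_n=0$ or $\ell_n|\xi_n|\to\infty$.
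\end{itemize}
For a small frame, put $D_n=\bar D=1$ if $(x_n)$ is bounded. Put $D_n=|x_n|$ and $\bar D=\infty$ if $|x_n|\to\infty$. We may assume that
\[
(x_n/D_n,\ \ell_n^2\xi_n/D_n)\longrightarrow(\bar x,\bar\eta).
\]
A small frame with $\bar D=\infty$ is \emph{outgoing} if $x_n\cdot\xi_n\ge0$. All other frames are outgoing by convention. The symmetry $u(t)\mapsto\bar u(-t)$ changes the sign of $\xi_n$, so any frame can be made outgoing. In the rest of this section the frame is outgoing, and it is large only if $g$ is asymptotically Euclidean.

We now define unitary maps $G_n(s)$ and $V(s)$ for $s\ge0$. For fixed and large frames, $G_n(s)=G_n$. For the fixed frame $V(s)=|g|^{1/4}U(s)|g|^{-1/4}$, and for a large frame $V(s)=e^{is\Delta}$.

For a small frame, let $\eps_n=\ell_n/D_n\to0$. Let $(X_n(s),\Xi_n(s))$ be the trajectory of $p=p_{D_n}$ that starts at $(x_n/D_n,\ell_n^2\xi_n/D_n)$. It converges locally uniformly to the trajectory $(X(s),\Xi(s))$ of $p_{\bar D}$ that starts at $(\bar x,\bar\eta)$. If $\bar D=\infty$, then $|X(s)|\ge1$ by \eqref{cone}. Let $G_n(s)$ be the map attached to
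\[
\big(D_nX_n(s),\ D_n\ell_n^{-2}\Xi_n(s),\ \ell_n\big),
\]
multiplied by $e^{isp(X_n,\Xi_n)/\eps_n^2}$. The usual computation for coherent states (see~\cite{CR}) shows that $v=G_n(s)^{-1}U(\ell_n^2s)f$ solves $i\partial_sv=P_n(s)v$. Up to a potential that tends to $0$ in $C^\infty_\loc$, $P_n(s)$ is the differential operator with Weyl symbol
\[
\eps_n^{-2}\big[p(X_n+\eps_ny,\Xi_n+\eps_n\zeta)-p(X_n,\Xi_n)-\eps_n\,dp(X_n,\Xi_n)(y,\zeta)\big].
\]
Its coefficients converge in $C^\infty_\loc$ to those of the operator $P(s)$ whose symbol is half the Hessian of $p_{\bar D}$ at $(X(s),\Xi(s))$. We let $V(s)$ be the propagator of this quadratic Hamiltonian. It is unitary and preserves the Schwartz class.

\begin{prop}\label{linear}
Let $V_n(s)=G_n(s)^{-1}U(\ell_n^2s)G_n$ and let $S<\infty$.
\begin{enumerate}
\item[\rm(i)] For $\phi\in L^2$, $V_n\phi\to V\phi$ in $L^\infty L^2\cap L^q$ on $[0,S]$.
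\item[\rm(ii)] If $(\phi_n)$ is bounded in $L^2$, then $(V_n\phi_n)$ is relatively compact in $L^2_\loc([0,S]\times\R^d)$.
\item[\rm(iii)] For $\phi\in L^2$, $\displaystyle\lim_{S\to\infty}\limsup_{n\to\infty}\|U(t)G_n\phi\|_{L^q([S\ell_n^2,\infty))}=0$.
\end{enumerate}
\end{prop}

Property (iii) is an extinction lemma in the sense of \cite{IP,J1}, where bubbles without a boost are treated. It holds in spite of conjugate points because geodesics of different speeds cannot arrive together.

\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
By the $L^2L^{2^*}$ bound and interpolation, it suffices to prove (i) in $L^\infty L^2$, for Schwartz $\phi$. For a small frame, put $w=\varphi(|y|/R)V(s)\phi$. Then $\|(i\partial_s-P_n)w\|_{L^1L^2}\to0$ as $n\to\infty$ and then $R\to\infty$, which proves (i). For a large frame, the metrics $g_{\ell_n}$ are uniformly elliptic and converge boundedly and almost everywhere to the flat one. This gives strong resolvent convergence, and hence (i). For the fixed frame $V_n=V$.

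Consider (ii) for fixed and large frames. By Lemma~\ref{smooth}, the spectral part $\ell_nH\ge K$ of the solution is $O((R/K)^{1/2})$ in $L^2([0,S]\times B_R)$ after rescaling. The other part has bounded derivatives in space and time, so Rellich's theorem applies.

For a small frame we use a commutator argument in the spirit of~\cite{DGL}. The principal symbol of $P_n$ converges to $\zeta\cdot e$, where $e=g_{\bar D}(X(s))^{-1}\zeta$ does not depend on $y$. Let $A$ be an operator with compactly supported kernel and symbol
\[
\varphi(|y|/R)^2\,\big(1-\varphi(|\zeta|/K)\big)^2\,|e|^{-2}\sum_je_j\arctan y_j .
\]
It has order $-1$, so $A$ and $\partial_sA$ have norm $O_R(1/K)$ on $L^2$. Up to an operator of norm $O(1/R)+O_R(1/K)+o_{n\to\infty}(1)$, the commutator $i[P_n,A]$ has the symbol
\[
2\varphi(|y|/R)^2\big(1-\varphi(|\zeta|/K)\big)^2|e|^{-2}\sum_j\frac{e_j^2}{1+y_j^2}\ \ge\ 2\varphi(|y|/R)^2\big(1-\varphi(|\zeta|/K)\big)^2\jb y^{-2}.
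\]
Let $v_n=V_n\phi_n$. Integrate $\frac d{ds}\langle Av_n,v_n\rangle$ over $[0,S]$ and use the sharp G\aa rding inequality. Letting $n$, $K$ and $R$ tend to infinity in turn, we find for every ball $B$ that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\big\|\big(1-\varphi(|\nabla|/K)\big)v_n\big\|_{L^2([0,S]\times B)}=0 .
\]
Since $\partial_sv_n$ is bounded in $L^\infty H^{-2}_\loc$, (ii) follows.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
For the fixed frame this is \eqref{str}. In the other cases we may assume by density that $\hat\phi\in C_c^\infty(\R^d\setminus\{0\})$. If (iii) fails, Theorem~\ref{thminv} applies to $U(t)G_n\phi$ on intervals $[S_n\ell_n^2,\infty)$ with $S_n\to\infty$. The bubble it provides at time $t_n$ has size at most $\sqrt{t_n}$. So there are unit vectors $\psi_n$, supported in balls of radius $C\sqrt{t_n}$, such that
\begin{equation}\label{refocus}
t_n/\ell_n^2\to\infty,\qquad|\langle U(t_n)G_n\phi,\psi_n\rangle|\ge c .
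\end{equation}

\noindent{\bf Case 1.} The frame is small. Omitting the index $n$, set
\[
\lambda=|\xi_n|+\ell^{-1},\qquad\vartheta=\frac1{\lambda\ell},\qquad k=\frac1{D\lambda}=\eps\vartheta,\qquad t_n=D^2k\sigma .
\]
Either $\vartheta=1$ and $\xi_n=0$, or $\vartheta\to0$ and we may assume that $\xi_n/\lambda$ tends to a unit vector $\eta_0$. In the variable $x/D$ the evolution is $\cU(\sigma)$, and $\psi_n$ lives in a ball of radius $C\sqrt{k\sigma}$. By \eqref{frame}, $\eps\le C\vartheta$, and by \eqref{refocus}, $\sigma\vartheta/\eps\to\infty$. Therefore
\begin{equation}\label{sizes}
\sqrt{k\sigma}+k\jb\sigma=o(\sigma\vartheta).
\end{equation}
If $\vartheta=1$, let $\eta_0$ be any nonzero vector that is not a negative multiple of $\bar x$. In both cases Lemmas~\ref{flow} and~\ref{egorov} apply to a small ball $\Omega$ around $(\bar x,\eta_0)$.

Take $\beta=1$ near this point, and take a vector valued $a$ with $a(x)=x$ on a large ball. On the support of $\psi_n$, the function $\jb\sigma a(x/\jb\sigma)$ equals a constant $z_n$, up to $O(\sqrt{k\sigma})$. Set $\Psi_n=G_n^{-1}U(-t_n)\psi_n$ and assume that $\Psi_n\weak\Psi$. Lemma~\ref{egorov} and \eqref{sizes} show, for each Schwartz function $\phi'$, that
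\begin{equation}\label{kernel}
\langle\Op_1(\beta_nb_n)\phi',\Psi_n\rangle\to0 .
\end{equation}
Here $\beta_n(y,\zeta)$ and $b_n(y,\zeta)$ are the values of $\beta$ and $(X_\sigma-z_n)/(\sigma\vartheta)$ at the point $(x_n/D+\eps y,\ \xi_n/\lambda+\vartheta\zeta)$. By Lemma~\ref{flow}, the derivatives of $b_n$ of positive order are bounded, $|\partial_\zeta b_n|\ge c$, and $\partial_yb_n=O(\eps\jb\sigma/\sigma\vartheta)$.

Suppose that $\vartheta\to0$. Then $\beta_n\to1$ and the second derivatives of $b_n$ tend to $0$. If $|b_n(0,0)|\to\infty$, we divide \eqref{kernel} by this number and get $\Psi=0$. Otherwise a component of $b_n$ tends to a nonconstant real affine function $b$, and $\Op_1(b)\Psi=0$. Such an operator has no kernel in $L^2$, so again $\Psi=0$.

Suppose that $\vartheta=1$. Then $\partial_yb_n\to0$. In the same way, either $\hat\Psi=0$ near $\eta_0$, or $b(\zeta)\hat\Psi(\zeta)=0$ near $\eta_0$ for a smooth map $b$ with $db\ne0$. The zero set of such a map has measure zero. Almost every $\eta_0$ is allowed, so $\Psi=0$. In both cases we contradict \eqref{refocus}.

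\medskip\noindent{\bf Case 2.} The frame is large. By (i), we can choose $S_n'\to\infty$ so slowly that $S_n'=o(t_n/\ell_n^2)$ and
\[
U(S_n'\ell_n^2)G_n\phi=G_ne^{iS_n'\Delta}\phi+o(1).
\]
Take $D=S_n'\ell_n$, $k=1/S_n'$ and $\sigma=t_n/(S_n'\ell_n^2)-1\to\infty$. In the variable $x/D$, these functions have the semiclassical measure $\delta_{x=2\eta}|\hat\phi(\eta)|^2d\eta$, where the Fourier transform is unitary. This measure carries all the mass, and has compact support in $\{x\cdot\eta>0\}$. Apply Lemma~\ref{egorov} with radial $a$, together with Lemma~\ref{flow}. At time $t_n$, the mass distribution of $|x|/\sigma$ converges weakly to the image of $|\hat\phi|^2d\eta$ under $\eta\mapsto2|\eta|$, which has no atoms. But $\psi_n$ lives in a ball of radius $C\sqrt{k\sigma}=o(\sigma)$. This contradicts \eqref{refocus}.
\end{proof}

We turn to the nonlinear equation. Let $c_n(s,y)$ be the function $|g|^{-1/d}$, written in the variables of $G_n(s)$. It converges boundedly and almost everywhere to a function $c(s,y)$. The \emph{limit equation} of the frame is
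\begin{equation}\label{limit}
V(s)^{-1}v(s)=v(0)-i\gamma\int_0^sV(s')^{-1}\big[c\,F(v)\big](s')\,ds' .
\end{equation}
By (i) and \eqref{str}, $\|V\phi\|_{L^q([0,\infty))}\le C\|\phi\|_2$. Duality and the Christ--Kiselev lemma~\cite{CK} give the corresponding inhomogeneous estimates. So solutions of \eqref{limit} in $CL^2\cap L^q$ are unique, both forward and backward in time.

\begin{lem}\label{weaklim}
Let $u_n$ be solutions of the equation in \eqref{nls}, bounded in $L^\infty L^2\cap L^q$ on $[t_n,t_n+S\ell_n^2]$. Put $v_n(s)=G_n(s)^{-1}u_n(t_n+\ell_n^2s)$ and assume that $v_n(0)\weak\phi$. Then \eqref{limit} has a solution $v$ on $[0,S]$ with $v(0)=\phi$. Moreover $v_n\weak v$ in $L^q$, and $v_n(s_n)\weak v(s)$ in $L^2$ whenever $s_n\to s$.
\end{lem}

\begin{proof}
By Lemma~\ref{steps} and (ii), a subsequence of $v_n$ converges almost everywhere to some $v$. Then $c_nF(v_n)\weak cF(v)$ in $L^{q'}$. For $\psi\in L^2$, Duhamel's formula reads
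\[
\langle v_n(s),V_n(s)\psi\rangle=\langle v_n(0),\psi\rangle-i\gamma\int_0^s\langle c_nF(v_n),V_n\psi\rangle\,ds' .
\]
By (i) we can pass to the limit, uniformly in $s$. By uniqueness, the whole sequence converges.
\end{proof}

\begin{defi}
A frame is \emph{flat} if it is large, or small with $\bar\eta=0$, or small with $\bar D=\infty$ and $\bar\eta$ parallel to $\bar x$. The other small frames are \emph{curved}.
\end{defi}

\begin{lem}\label{flat}
In a flat frame, every solution of \eqref{limit} with $\|v(0)\|_2^2<m_*$ extends to $[0,\infty)$ with finite $L^q$ norm.
\end{lem}

\begin{proof}
For a large frame, \eqref{limit} is the Euclidean equation. For a small one let $\bar g$ be the constant metric $g_{\bar D}(\bar x)$. If $\bar\eta=0$, then $P=-\Delta_{\bar g}$ and $c=|\bar g|^{-1/d}$. So $|\bar g|^{-1/4}v$ solves \eqref{nls} for the flat metric $\bar g$, with mass $\|v\|_2^2$, and Dodson's theorem applies.

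In the last case $\bar\eta=\nu\bar x$ with $\nu>0$. Then $X(s)=r\bar x$ with $r=1+2\nu s$, and $g_\infty=\bar g$ along this ray. Let primes denote components orthogonal to $\bar x$, and let $|\cdot|_{\bar g}$ be the norm that $\bar g$ defines on vectors or covectors. By \eqref{conic}, the symbol of $P$ is
\[
|\zeta|^2+|\zeta'-\nu y'/r|_{\bar g}^2-|\zeta'-\nu y'/r|^2 .
\]
The substitution $v=e^{i\nu(|y'|^2-|y'|_{\bar g}^2)/2r}\,w$ turns $i\partial_s-P$ into $i\partial_s+\Delta_{\bar g}$ and preserves the nonlinearity. We conclude as before.
\end{proof}

\begin{rmk}\label{sharp}
Let $\gamma=-1$ and take a frame $(0,0,\ell_n)$ with $\ell_n\to0$. Its limit equation has a standing wave $e^{is}\phi$ of mass $\|Q\|_2^2$. By Lemma~\ref{weaklim}, the solutions with data $G_n\phi$ cannot be bounded in $L^q([0,1])$.
\end{rmk}

\section{Global existence}\label{global}

Let $T_0=1$. If $g$ is asymptotically Euclidean we also allow $T_0=\infty$, and only then do we consider large frames. Let $L(m)$ be the supremum of $\|u\|_{L^q(J)}$ over all solutions of mass at most $m$ on compact intervals $J$ with $|J|\le T_0$. Set
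\[
m_c=\sup\{m;\ L(m)<\infty\}>0 .
\]
Throughout this section we assume that $m_c<m_*$.

A \emph{critical sequence} is a sequence of solutions $u_n$ on such intervals $J_n$, with $\limsup\|u_n\|_2^2\le m_c$ and $\|u_n\|_{L^q(J_n)}\to\infty$. Critical sequences exist. Times $t_n\in J_n$ are \emph{central} if the $L^q$ norms of $u_n$ on both sides of $t_n$ tend to infinity.

We use the standard stability lemma (see \cite{TVZ}), whose proof needs only \eqref{str}. Suppose that $\tilde u$ is a solution with $\|\tilde u\|_{L^q(J)}\le A$, that $t_0\in J$, and that $\|U(t-t_0)f\|_{L^q(J)}\le\eps(A)$. Then the solution equal to $\tilde u(t_0)+f$ at time $t_0$ has $L^q(J)$ norm at most $A+1$. The next lemma is the removal step of Bourgain's induction argument~\cite{Bo2}.

\begin{lem}\label{remove}
For each $\delta>0$ there is $\eps>0$ with the following property. Let $(u_n)$ be a critical sequence on intervals $J_n'$, let $t_n'\in J_n'$, and let $\|\psi_n\|_2=1$. If $\liminf|\langle u_n(t_n'),\psi_n\rangle|\ge\delta$, then $\liminf\|U(t-t_n')\psi_n\|_{L^q(J_n')}\ge\eps$.
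\end{lem}

\begin{proof}
For large $n$, the function $u_n(t_n')-\langle u_n(t_n'),\psi_n\rangle\psi_n$ has mass at most $m_c-\delta^2/2$. The solution with this value at $t_n'$ therefore exists on $J_n'$, with $L^q$ norm at most $L(m_c-\delta^2/2)$. If the conclusion failed for a small enough $\eps$, the stability lemma would bound a subsequence of $\|u_n\|_{L^q(J_n')}$.
\end{proof}

Now let $(u_n)$ be a critical sequence and let $t_n$ be central. Suppose that $G_n^{-1}u_n(t_n)\weak\phi\ne0$ in an outgoing frame. By Helly's theorem we may assume that
\[
\Sigma(s)=\lim_{n\to\infty}\|u_n\|_{L^q(J_n\cap[t_n,t_n+\ell_n^2s])}\in[0,\infty]
\]
exists for all $s\ge0$. Let $T=\sup\{s;\ \Sigma(s)<\infty\}$. For $s<T$, the times $t_n+\ell_n^2s$ eventually belong to $J_n$ and are central. Lemma~\ref{weaklim} provides a solution $v$ of \eqref{limit} on $[0,T)$ with $v(0)=\phi$.

\begin{prop}\label{key}
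We have $T>0$, $\|v\|_{L^q([0,T))}=\infty$ and $\|\phi\|_2^2=m_c$. In particular the frame is not flat, and $G_n^{-1}u_n(t_n)\to\phi$ strongly.
\end{prop}

\begin{proof}
Suppose that $T=0$ or that $v\in L^q([0,T))$. In the first case put $v_+=\phi$. In the second case, $v_+=\lim_{s\to T}V(s)^{-1}v(s)$ exists in $L^2$. If it vanished, then \eqref{limit} would give $\|v\|_{L^q([s,T))}\le C\|v\|_{L^q([s,T))}^{1+4/d}$. Then $v$ would vanish near $T$, and $\phi=0$ by uniqueness. So $v_+\ne0$.

Choose $s_1<T<s_2$ close to $T$. We take $s_1=0$ if $T=0$, and we take $s_1$ large and $s_2=\infty$ if $T=\infty$. Then $(u_n)$ is a critical sequence on $J_n'=J_n\cap(t_n+\ell_n^2[s_1,s_2])$. Let
\[
t_n'=t_n+\ell_n^2s_1,\qquad\psi_n=U(\ell_n^2s_1)G_nv_+/\|v_+\|_2 .
\]
By Lemma~\ref{weaklim} and Proposition~\ref{linear}(i),
\[
|\langle u_n(t_n'),\psi_n\rangle|\longrightarrow|\langle V(s_1)^{-1}v(s_1),v_+\rangle|/\|v_+\|_2\ge\tfrac12\|v_+\|_2 .
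\]
On the other hand, $\limsup\|U(t-t_n')\psi_n\|_{L^q(J_n')}$ is as small as we please when $s_1$ and $s_2$ approach $T$. This follows from Proposition~\ref{linear}(i) if $T<\infty$, and from (iii) if $T=\infty$. We have contradicted Lemma~\ref{remove}, and the first two claims are proved.

If $\|\phi\|_2^2<m_c$, the solutions equal to $G_n\phi$ at time $t_n$ are bounded in $L^q(J_n)$. By Lemma~\ref{weaklim} and uniqueness, they also converge weakly to $v$ in the frame. Then $v\in L^q([0,T))$, which is false. So $\|\phi\|_2^2=m_c<m_*$, and Lemma~\ref{flat} shows that the frame is not flat.
\end{proof}

By time reversal, the last sentence of the proposition and the identity $\|\phi\|_2^2=m_c$ also hold for frames that are not outgoing.

\begin{prop}\label{fixed}
Let $(u_n)$ be a critical sequence and let $I_n\subset J_n$ be intervals with central endpoints and $\|u_n\|_{L^q(I_n)}=1$. Then, along a subsequence, $\inf_n|I_n|>0$ and there are $t_n\in I_n$ such that $u_n(t_n)$ converges strongly in $L^2$.
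\end{prop}

\begin{proof}
The sequence is controlled on $I_n$. Theorem~\ref{thminv} gives central times $t_n\in I_n$ and a frame with $\ell_n^2\le|I_n|$ in which $u_n(t_n)$ has a nonzero weak limit. By Proposition~\ref{key}, this frame is fixed or curved, and in the first case we are done. We assume that it is curved and outgoing, and produce a flat frame.

\medskip\noindent{\bf Step 1.} The whole solution follows the geodesic.

For $s<T$ we have $v(s)\neq0$ by uniqueness. Proposition~\ref{key}, applied to the frame $G_n(s)$ at the times $t_n+\ell_n^2s$, gives $\|v(s)\|_2^2=m_c$. So the convergence $v_n(s_n)\to v(s)$ of Lemma~\ref{weaklim} is strong. That is, $v_n\to v$ in $C([0,S];L^2)$ for all $S<T$.

Choose $s_j<s_j'<T$ with $s_j\to T$ and $\|v\|_{L^q([s_j,s_j'])}$ large. For each $j$ choose $n=n_j$ so large that the following hold, where $D=D_n$ and $\ell=\ell_n$.
\begin{enumerate}
\item[(a)] There is an interval $I_j'\subset t_n+\ell^2[s_j,s_j']$ with $\|u_n\|_{L^q(I_j')}=1$. The $L^q$ norm of $u_n$ on each side of $I_j'$ is at least $j$.
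\item[(b)] For $s\in[s_j,s_j']$, the function $|g|^{1/4}u_n(t_n+\ell^2s)$ has mass at most $1/j$ outside $\{|x-DX(s)|\le D/j\}$. Its Fourier transform has mass at most $1/j$ outside $\{|\xi-D\ell^{-2}\Xi(s)|\le D\ell^{-2}/j\}$.
\end{enumerate}
Property (b) can be achieved because $\ell_n/D_n\to0$.

\medskip\noindent{\bf Step 2.} Conclusion.

Apply Theorem~\ref{thminv} to $u_{n_j}$ on $I_j'$. We get a frame $(x_j',\xi_j',\ell_j')$ with $(\ell_j')^2\le|I_j'|$, and a nonzero weak limit at central times $t_{n_j}+\ell^2s_j''$. By Proposition~\ref{key} this frame is not flat. Since $\bar\eta\neq0$ we have $|\Xi(s)|\sim1$, so by (b) either the position or the frequency of the solution tends to infinity. Hence the new frame is not fixed either.

It is therefore curved. Thus $\ell_j'=o(\jb{x_j'})$ and $(\ell_j')^2|\xi_j'|\sim\jb{x_j'}$, and in particular $\ell_j'|\xi_j'|\to\infty$. The weak limit is not zero, so (b) forces
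\[
x_j'=DX(s_j'')+o\big(D+\jb{x_j'}\big),\qquad\xi_j'=D\ell^{-2}\big(\Xi(s_j'')+o(1)\big).
\]
In particular $\jb{x_j'}\ge cD$. If $T<\infty$, then
\[
\frac{(\ell_j')^2|\xi_j'|}{\jb{x_j'}}\le C\frac{(\ell_j')^2}{\ell^2}\le C(T-s_j)\to0 ,
\]
and the new frame is flat. If $T=\infty$, then $s_j''\to\infty$. By Lemma~\ref{flow}, $|x_j'|\to\infty$ and the angle between $x_j'$ and $\xi_j'$ tends to $0$, so the new frame is again flat. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmglobal}]
Take $T_0=1$. It is enough to show that $m_c\ge m_*$. If not, there is a critical sequence. Cut $J_n$ into a slowly increasing number of equal parts, and keep the part with the largest $L^q$ norm. We obtain a critical sequence with $|J_n|\to0$. Its intervals contain intervals $I_n$ as in Proposition~\ref{fixed}. But $|I_n|\to0$, which contradicts that proposition.
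\end{proof}

\section{Further results: scattering}\label{further}

In this section $g$ is asymptotically Euclidean and $T_0=\infty$.

\begin{proof}[Proof of Theorem~\ref{thmalt}]
If $L(m)<\infty$, the first alternative holds, and scattering follows from \eqref{str}. Otherwise $m_c\le m<m_*$. By Proposition~\ref{fixed}, a critical sequence converges strongly at some central times, to a function $u_0$ of mass $m_c$. The solution $u$ with this datum is global by Theorem~\ref{thmglobal}. In the fixed frame, \eqref{limit} is just \eqref{nls}. So Proposition~\ref{key}, applied in both directions of time, shows that $u$ has infinite $L^q$ norm on both half-lines.

Let $(t_n)$ be any sequence of times, and choose $t_n'>t_n$ with $\|u\|_{L^q([t_n,t_n'])}=1$. The restrictions of $u$ to large enough intervals form a critical sequence for which $t_n$ and $t_n'$ are central. By Proposition~\ref{fixed}, $u(t_n'')$ converges in $L^2$ for some $t_n''\in[t_n,t_n']$. By Proposition~\ref{key}, the solution that starts from the limit has $L^q$ norm greater than $2$ on some interval $[-A,0]$. Continuity of the flow gives $t_n''-t_n\le A$ for large $n$. It then shows that a subsequence of $u(t_n)$ converges.
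\end{proof}

To exclude a compact orbit we use a Morawetz inequality. Since $u$ is only in $L^2$, it has to be truncated in frequency. We follow Dodson's method of long-time Strichartz estimates~\cite{D1}, with local smoothing in place of bilinear estimates.

For $N\in2^{\N/2}$ let $P_N=e^{\Delta_g/N^2}$, and write $2_*=(2^*)'$. The metric has bounded geometry, so $\|\nabla e^{t\Delta_g}\|_{L^{2^*}\to L^{2^*}}\le Ct^{-1/2}$ for $t\le1$. By duality,
\begin{equation}\label{heat}
\|(1-P_N)f\|_{2_*}\le CN^{-1}\|\nabla f\|_{2_*}.
\end{equation}

\begin{lem}\label{long}
Let $u$ be a global solution with relatively compact orbit, and let $E_N=P_NF(u)-F(P_Nu)$. Then, as $N\to\infty$,
\[
N^{-1}\|\nabla P_Nu\|_{L^2([0,N];L^{2^*})}+\|E_N\|_{L^2([0,N];L^{2_*})}\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Norms are taken over $[0,T]$ with $T\ge1$, and $o(1)$ refers to $N\to\infty$, uniformly in $T$. Put
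\[
w_N=|(1-P_N)u|+N^{-1}|\nabla P_Nu|,\qquad Y(N)=\|w_N\|_{L^2L^{2^*}},\qquad Z(N)=\|(1-P_N)u\|_{L^2L^{2^*}} .
\]
By compactness, $\|u\|_{L^2L^{2^*}}\le CT^{1/2}$. Since $P_K-P_{K/\sqrt2}=P_K(1-P_K)$, telescoping gives
\begin{equation}\label{YZ}
Y(N)\le CN^{-1}T^{\frac12}+C\sum_{K\le N}\frac KNZ(K).
\end{equation}

We claim that for each $R\ge1$,
\begin{equation}\label{local}
\|w_N\|_{L^2([0,T]\times B_R)}=o(1)\,(T/N)^{\frac12}.
\end{equation}
It suffices to consider unit time intervals $[t_0,t_0+1]$. For a linear solution, Lemma~\ref{smooth} and Caccioppoli's inequality bound the left side by $C_RN^{-1/2}\|u(t_0)\|_2$. By the Christ--Kiselev lemma, the bound for a solution with source $f$ is $C_RN^{-1/2}(\|u(t_0)\|_2+\|f\|_{L^{q'}})$. If the datum and the source are smooth and compactly supported, the left side is $O(N^{-1})$. The pairs $(u(t_0),F(u)(t_0+\cdot))$ form a relatively compact subset of $L^2\times L^{q'}([0,1])$. So \eqref{local} follows by density.

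Write $F(u)=F(P_Nu)+(F(u)-F(P_Nu))$ and use \eqref{heat}. At each time,
\[
\|(1-P_N)F(u)\|_{2_*}+\|E_N\|_{2_*}\le C\|Ww_N\|_{2_*},\qquad W=|u|^{\frac4d}+|P_Nu|^{\frac4d}.
\]
The functions $W$ stay in a compact subset of $L^{d/2}$. Given $\delta>0$, we can thus write $W\le W'+C_\delta1_{B_R}$, with $\|W'\|_{d/2}\le\delta$ and $R=R(\delta)$. By H\"older's inequality and \eqref{local},
\begin{equation}\label{source}
\|(1-P_N)F(u)\|_{L^2L^{2_*}}+\|E_N\|_{L^2L^{2_*}}\le C\delta Y(N)+o(1)(T/N)^{\frac12}.
\end{equation}
The endpoint case of \eqref{str} now gives $Z(N)\le C\delta Y(N)+o(1)(1+(T/N)^{1/2})$.

Let $y(N)=\sup_{T\ge1}Y(N)/(1+(T/N)^{1/2})$, which is finite. By \eqref{YZ},
\[
y(N)\le C\delta\sum_{K\le N}(K/N)^{\frac12}y(K)+o(1).
\]
For small $\delta$, this shows first that $y$ is bounded and then that $y(N)\to0$. Take $T=N$ and use \eqref{source} once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmscat}]
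Suppose that $u\ne0$ has a relatively compact orbit. Then $w=P_Nu$ solves $(i\partial_t+\Delta_g)w=F(w)+E_N$. Let $M(t)=2\,\mathrm{Im}\int\bar w\,\nabla a\cdot\nabla w$. As in \eqref{virial},
\[
M'=4\int\nabla_g^2a(\nabla w,\nabla\bar w)-\int\Delta_g^2a\,|w|^2+\frac4{d+2}\int\Delta_ga\,|w|^q+O\Big(\int|E_N|\big(|\nabla w|+|w|\big)\Big).
\]
By \eqref{mor}, the first and third terms are nonnegative. By compactness, for large $N$ the second is at least a constant $c>0$ independent of $t$. Compactness also gives $\sup_t|M(t)|\le C\sup_t\|\nabla P_Nu(t)\|_2=o(N)$. By Lemma~\ref{long} and the bound $\|w\|_{L^2([0,N];L^{2^*})}\le CN^{1/2}$, the integral of the error over $[0,N]$ is $o(N)$. Hence $cN\le o(N)$, which is absurd. Theorem~\ref{thmalt} gives the first assertion.

For the second, take $a=\jb x-\kappa\log\jb x$, with $\kappa=\kappa(d)>0$ small. For the flat metric,
\[
\nabla^2a\ge c\jb x^{-2}I,\qquad-\Delta^2a\ge c\jb x^{-4}.
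\]
On compact sets this holds because $\nabla^2\jb x>0$ and $\Delta^2\jb x<0$. At infinity, the eigenvalues of $\nabla^2a$ behave like $\kappa r^{-2}$ and $r^{-1}$. Also, $-\Delta^2a$ behaves like $(d-1)(d-3)r^{-3}$ if $d\ge4$, and like $2\kappa r^{-4}$ if $d=3$. Replacing the flat metric by $g$ changes $\nabla^2a$ by $O(\eps_0\jb x^{-2})$ and $\Delta^2a$ by $O(\eps_0\jb x^{-4})$. So \eqref{mor} holds when $\eps_0$ is small.
\end{proof}

\end{document}
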